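\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SO}{SO}

\title{\textsc{Density of real Noether--Lefschetz loci and algebraic curves on real surfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the connected components of the space of smooth real surfaces of degree $d\geq 4$ in $\PP^3$ in which the real Noether--Lefschetz locus is dense. It is dense if the Euler characteristic of the real locus is smaller than $h^{1,1}$, and it is empty in the only other case, that of equality. On a surface of the first kind, every smooth closed curve is a limit of real algebraic curves lying on nearby surfaces of the same degree. Both results come from a density theorem for real variations of Hodge structure of weight two with orthogonal monodromy. Its proof derives the real form of Green's infinitesimal criterion from the Ax--Schanuel theorem.
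\end{abstract}

\section{Introduction}\label{intro}

Let $B$ be a smooth, geometrically connected, quasi-projective variety of dimension $N$ over $\RR$, and let $\sigma$ be complex conjugation on $B(\CC)$. Let
\[
\VV=(\VV_\ZZ,F^\bullet,Q)
\]
be a polarized variation of torsion-free integral Hodge structures on $B(\CC)$, with Hodge types $(2,0)$, $(1,1)$ and $(0,2)$. We put $p=h^{2,0}$ and assume $p\geq1$. We write $m$ for the generic rank of the differential of the period map.

Assume that $\VV$ carries a \emph{real structure}. By this we mean a locally constant family of isometries $F_\infty\colon V_{\ZZ,t}\to V_{\ZZ,\sigma(t)}$ with $F_\infty^2=1$, whose $\CC$-linear extensions send $H^{i,j}_t$ onto $H^{j,i}_{\sigma(t)}$. The primitive cohomology of a smooth projective family of surfaces over $B$ is an example \cite[I, Lemma 2.4]{Sil}.

For $t\in B(\RR)$ and $\eps=\pm$, let $V^\eps_{\ZZ,t}$ be the sublattice on which $F_\infty$ acts by $\eps1$. Define
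\begin{equation}\label{defs}
a^\eps=\dim_\CC\big(V^\eps_{\CC,t}\cap H^{1,1}_t\big),\qquad
\rho^\eps(t)=\rk\big(V^\eps_{\ZZ,t}\cap H^{1,1}_t\big).
\end{equation}
As $F_\infty$ exchanges $H^{2,0}_t$ and $H^{0,2}_t$, the lattice $V^\eps_{\ZZ,t}$ has rank $p+a^\eps$. So $a^\eps=a^\eps(K)$ depends only on the connected component $K$ of $B(\RR)$ that contains $t$. Clearly $\rho^\eps(t)\leq a^\eps(K)$. In a family of surfaces, the classes of real curves have sign $\eps=-$.

\begin{condition}\label{cond}
The rank of $\VV$ is at least $5$, and the Zariski closure of its monodromy group contains the special orthogonal group of $Q$.
\end{condition}

\noindent
The main result says that, under this condition on the complex variation, the bound $\rho^\eps\leq a^\eps$ is the only obstruction coming from the real structure.

\begin{theorem}\label{main}
Assume Condition \ref{cond}. Let $K$ be a connected component of $B(\RR)$, and let $r^+,r^-\geq0$ be integers with $(r^++r^-)p\leq m$. Then the set
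\[
\{t\in K:\ \rho^+(t)\geq r^+\text{ and }\rho^-(t)\geq r^-\}
\]
is dense in $K$ if $r^+\leq a^+(K)$ and $r^-\leq a^-(K)$, and is empty otherwise. If $(r^++r^-)p<m$, the same holds for the set where $\rho^+(t)=r^+$ and $\rho^-(t)=r^-$.
\end{theorem}

\noindent
The Hodge classes can also be prescribed modulo any integer; see Theorem \ref{precise}.

To state the applications, fix $d\geq4$ and let $B_d$ be the variety of smooth surfaces of degree $d$ in $\PP^3_\RR$. Put
\[
p_d=\binom{d-1}{3},\qquad m_d=\binom{d+3}{3}-16,\qquad h_d=\frac{d(2d^2-6d+7)}{3}.
\]
These are the geometric genus, the number of moduli and the Hodge number $h^{1,1}$ of such a surface. Note that $m_d-p_d=2d^2-14>0$. The Euler characteristic $\chi=\chi(X(\RR))$ is constant on each component of $B_d(\RR)$, and satisfies the Comessatti--Petrovskii--Oleinik inequalities $2-h_d\leq\chi\leq h_d$.

For $X\in B_d(\RR)$, let $H^1_{\rm alg}(X(\RR),\ZZ/2)$ be the group of classes $w_1(L(\RR))$ with $L\in\Pic X$. It is Poincar\'e dual to the group of homology classes of real algebraic curves on $X$, and it contains the class $\eta$ of a plane section. If $X'$ is close to $X$, we identify the cohomology of $X'(\RR)$ with that of $X(\RR)$.

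\begin{theorem}\label{appl}
\begin{enumerate}
\item[\textbf{A.}] Let $K$ be a connected component of $B_d(\RR)$. The surfaces $X\in K$ with $\Pic X\neq\ZZ\cdot\mathcal O_X(1)$ are dense in $K$ if $\chi<h_d$, and there are none if $\chi=h_d$.

More generally, let $r^+,r^-\geq0$ satisfy $(r^++r^-)p_d<m_d$. The surfaces $X\in K$ with
\[
\rk\Pic X=1+r^-,\qquad \rk\Pic X_\CC=1+r^++r^-
\]
are dense in $K$ if $2-h_d+2r^+\leq\chi\leq h_d-2r^-$, and there are none otherwise. In particular, the surfaces with $\rk\Pic X_\CC=2$ are dense in all of $B_d(\RR)$.

\item[\textbf{B.}] Let $X\in B_d(\RR)$ have a real point. Let $A\subset H^1(X(\RR),\ZZ/2)$ be a subgroup containing $\eta$, put $r=\dim A/\langle\eta\rangle$, and assume $rp_d<m_d$. Then $X$ is a limit of surfaces $X'\in B_d(\RR)$ with $H^1_{\rm alg}(X'(\RR),\ZZ/2)=A$ if and only if $\chi\leq h_d-2r$.

If $\chi<h_d$, then for every compact one-dimensional $C^\infty$ submanifold $\gamma\subset X(\RR)$ there are surfaces $X_n\to X$ in $B_d(\RR)$ and smooth real algebraic curves $C_n\subset X_n$ such that $C_n(\RR)\to\gamma$ in the $C^\infty$ topology.

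\item[\textbf{C.}] Let $Y$ be a smooth, projective, geometrically connected threefold over $\RR$. Let $B$ parametrize the smooth members $X_t$ of a very ample complete linear system on $Y$, and let $\VV$ be their vanishing cohomology. Assume that $p\geq1$ and $\rk\VV\geq5$, and that Green's condition holds at one complex point: for some $t\in B(\CC)$ and $\lambda\in H^{1,1}_t$, the map
\begin{equation}\label{green}
\overline\nabla\lambda\colon T_tB(\CC)\longrightarrow H^{0,2}_t
\end{equation}
induced by the Gauss--Manin connection is surjective. Let $K$ be a component of $B(\RR)$. The $t\in K$ such that $X_t$ has a real line bundle whose class does not come from $H^2(Y(\CC),\QQ)$ are dense in $K$ if $a^-(K)>0$, and there are none otherwise.
\end{enumerate}
\end{theorem}

\begin{remark}
The surface has to move in Theorem \ref{appl}.B. A very general $X\in B_d(\RR)$ has $H^1_{\rm alg}(X(\RR),\ZZ/2)=\langle\eta\rangle$, and then only curves of class $0$ or $\eta$ can be approximated on $X$ itself. We make no claim in the range $(r^++r^-)p>m$, where the intersections involved are unlikely ones. Nor do we decide for which $d$ the value $\chi=h_d$ is attained.
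\end{remark}

Over $\CC$, the density of the Noether--Lefschetz locus in $B_d(\CC)$ is a theorem of Ciliberto--Harris--Miranda and Green \cite{CHM}. Green's argument needs only one class $\lambda$ for which \eqref{green} is surjective. Voisin \cite{Voi06} proved that such classes exist for suitable ample surfaces in uniruled and Calabi--Yau threefolds. None of this gives information about the thin subset $B(\RR)$ of $B(\CC)$.

A real form of Green's criterion was developed by Benoist and Wittenberg \cite[\S7.2]{BW2} and Benoist \cite[\S1]{Ben18}. It requires \eqref{green} to be surjective for a class $\lambda$ in the subspace $V^-_{\CC,t}\cap H^{1,1}_t$, at a point $t$ of the component under study. This subspace may be very small, and a priori it could consist entirely of classes for which \eqref{green} is not surjective. Using determinantal curves, Benoist verified the criterion for surfaces in $\PP^3$ without real points, and so obtained density among those surfaces \cite[Theorem 0.2]{Ben18}. He also observed that density fails for quartics whose real locus consists of ten spheres \cite[Remark 1.5]{Ben18}. This left the question of which components behave in which way. For $d\geq5$ we know of no earlier answer for a prescribed component with real points.

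Theorem \ref{appl}.A answers the question for every component, and shows that the ten spheres, with $\chi=20=h_4$, illustrate the only way density can fail. Theorem \ref{appl}.C carries any complex verification of Green's condition in a very ample linear system over to $\RR$. The lack of a real analogue of Voisin's theorem was pointed out in \cite[Introduction]{Ben19}. As for Theorem \ref{appl}.B, the algebraic classes on real K3 surfaces were studied through periods by Mangolte \cite{Man}; see \cite{KM} for the approximation of curves on real surfaces.

Our proof constructs no special surface. We restrict Green's map to the classes of given sign, and compute the dimension of one of its fibres with the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}. The point is that, at a Hodge generic parameter, this theorem controls the Hodge locus of \emph{every} nonzero real class of type $(1,1)$. It therefore does not matter how the eigenspaces of $F_\infty$ sit in $H^{1,1}$. The use of Ax--Schanuel to produce Hodge loci is due to Khelifa--Urbanik \cite{KU} and Eterovi\'c--Scanlon \cite{ES}, who prove density in $B(\CC)$. The density in $B_d(\CC)$ of surfaces of Picard number exactly two is proved in \cite{BKU}. The passage from a real submersion to integral classes follows \cite{BW2,Ben18}. We move a holomorphic rank condition to the real locus by the identity principle, as de Gaay Fortman does in weight one \cite[\S2]{dGF}.

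\subsection{Outline of the paper}
Section \ref{family} proves Theorem \ref{main}, using a dimension estimate that is established in Section \ref{generic}. Section \ref{reallocus} relates the anti-invariant cohomology of a surface to curves on its real locus. Theorem \ref{appl} is deduced in Section \ref{proofs}.

\section{Real Hodge Classes in Family}\label{family}

In this section and the next we assume Condition \ref{cond}. Fix a component $K$ and a point $b\in K$. Choose a $\sigma$-stable neighbourhood $\Delta\subset B(\CC)$ of $b$ that is a ball in coordinates in which $\sigma$ is complex conjugation. Its fixed locus $\Delta(\RR)$ is a real ball in $K$.

We trivialize $\VV_\ZZ$ over $\Delta$ and call its fibre $V_\ZZ$. Then $F_\infty$ is a constant involution of $V_\ZZ$, and
\begin{equation}\label{conj}
F_\infty\big(\overline{F^1_t}\big)=F^1_{\sigma(t)}\qquad(t\in\Delta).
\end{equation}
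A vector of $V_\RR$ has type $(1,1)$ at $t$ if and only if it lies in $F^1_t$. The form $Q$ is definite on $V_\RR\cap H^{1,1}_t$. For a subspace $W\subset V_\CC$, we consider the closed analytic set
\[
Z_W=\{t\in\Delta:\ W\subset F^1_t\}.
\]

Let $\eps_1,\dots,\eps_r$ be signs, of which $r^+$ are $+$ and $r^-$ are $-$. We assume that
\begin{equation}\label{hyp}
r^+\leq a^+(K),\qquad r^-\leq a^-(K),\qquad rp\leq m.
\end{equation}

\begin{theorem}\label{precise}
Let $v_i\in V^{\eps_i}_\QQ$ for $1\leq i\leq r$, and let $e\geq1$ be an integer. There exist $t\in\Delta(\RR)$ and linearly independent vectors
\[
w_i\in v_i+eV_\ZZ^{\eps_i}
\]
of type $(1,1)$ at $t$. If $rp<m$, they can be chosen so that the $w_i$ span $V_\QQ\cap H^{1,1}_t$.
\end{theorem}

Since $b$ is arbitrary and $\Delta$ may be taken as small as we like, this gives the density statements of Theorem \ref{main}. The emptiness statements follow from $\rho^\eps\leq a^\eps$.

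We now define the map used in the proof. The projection $V^\eps_\CC\to V_\CC/F^1_b$ is onto, because $\alpha\in H^{0,2}_b$ is congruent to $\alpha+\eps F_\infty\alpha$ modulo $F^1_b$. After shrinking $\Delta$, the same is true at every $t\in\Delta$. The spaces
\[
E^\eps_t=V^\eps_\CC\cap F^1_t
\]
then form a holomorphic vector bundle of rank $a^\eps$ on $\Delta$. If $v\in E^\eps_t$, then $\bar v=\eps F_\infty\bar v$ lies in $E^\eps_{\sigma(t)}$ by \eqref{conj}.

Let $E$ be the total space of $E^{\eps_1}\oplus\dots\oplus E^{\eps_r}$, let $T=V^{\eps_1}_\RR\times\dots\times V^{\eps_r}_\RR$, and define
\[
\Phi\colon E\longrightarrow T_\CC,\qquad (t,w_1,\dots,w_r)\longmapsto(w_1,\dots,w_r).
\]
The manifold $E$ is connected, the map $\Phi$ is holomorphic, and
\begin{equation}\label{dim}
\dim E-\dim T_\CC=N-rp.
\end{equation}
The projection to $\Delta$ identifies $\Phi^{-1}(w)$ with $Z_{\langle w\rangle}$, where $\langle w\rangle$ is the span of the $w_i$.

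The anti-holomorphic involution $(t,w)\mapsto(\sigma(t),\bar w)$ of $E$ is carried by $\Phi$ to complex conjugation on $T_\CC$. Its fixed locus $E(\RR)$ is the real vector bundle over $\Delta(\RR)$ with fibres $\prod_i(V_\RR^{\eps_i}\cap H^{1,1}_t)$. We obtain a diagram of real manifolds
\[
\Delta(\RR)\longleftarrow E(\RR)\xrightarrow{\ \Phi_\RR\ }T.
\]

\subsection{Proving the density theorem}

\begin{proposition}\label{open}
There is a nonempty open subset $\Omega\subset E(\RR)$, stable under $(t,w)\mapsto(t,cw)$ for all $c>0$, such that every $(t,w)\in\Omega$ has the following properties.
\begin{enumerate}
\item[(i)] The vectors $w_1,\dots,w_r$ are linearly independent.
\item[(ii)] The map $\Phi$ is a submersion at $(t,w)$.
\item[(iii)] If $rp<m$, then $\dim_tZ_{\langle w,u\rangle}<N-rp$ for all $u\in V_\RR\cap H^{1,1}_t$ with $u\notin\langle w\rangle$.
\end{enumerate}
\end{proposition}

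We first explain how the theorem follows.

\begin{proof}[Proof of Theorem \ref{precise}]
At a point of $E(\RR)$, the differential of $\Phi$ is the complexification of that of $\Phi_\RR$. By (ii), $\Phi_\RR$ is a submersion on $\Omega$, so $\Phi_\RR(\Omega)$ is a nonempty open cone in $T$. Such a cone contains balls of arbitrarily large radius. It therefore meets the translated lattice $\prod_i(v_i+eV_\ZZ^{\eps_i})$. Choose $(t,w)\in\Omega$ with $w$ in this translated lattice. By (i), this proves the first assertion.

Suppose that $rp<m$. By (ii) and \eqref{dim}, $Z_{\langle w\rangle}$ is a complex manifold of dimension $N-rp$ near $t$. It is stable under $\sigma$, because $w$ is real. Let $Z^\circ$ be a small connected $\sigma$-stable neighbourhood of $t$ in this manifold.

For $u\in V_\QQ$ outside $\langle w\rangle$, the analytic subset $Z^\circ\cap Z_{\langle w,u\rangle}$ of $Z^\circ$ is proper. Otherwise $u$ would have type $(1,1)$ at $t$ and would contradict (iii). There are countably many such $u$. By Lemma \ref{identity} below, some real point of $Z^\circ$ lies in none of these subsets. At that point the $w_i$ span the rational Hodge classes.
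\end{proof}

\begin{proof}[Proof of Proposition \ref{open}]
We use the following result of Section \ref{generic} (Lemma \ref{existgeneric} and Proposition \ref{estimate}). There is a point $t_0\in\Delta(\RR)$ such that
\begin{equation}\label{key}
\codim_{t_0}Z_W\geq\min(p\dim W,\,m)\quad\text{for every real subspace }W\subset V_\RR\cap H^{1,1}_{t_0}.
\end{equation}
We also use that the local fibre dimension $x\mapsto\dim_xf^{-1}(f(x))$ of a holomorphic map $f$ is upper semicontinuous \cite[\S3.4]{Fis}.

By \eqref{hyp}, there is a point $x_0=(t_0,w^0)\in E(\RR)$ for which the $w^0_i$ are linearly independent. Since $rp\leq m$, estimate \eqref{key} shows that the fibre of $\Phi$ through $x_0$ has dimension at most $N-rp$ at $x_0$. The same bound then holds at all points near $x_0$.

The points where $d\Phi$ has its maximal rank form a dense open subset of $E$. At such a point the fibre has dimension $\dim E-\rk d\Phi$. Taking one near $x_0$ and comparing with \eqref{dim}, we see that the maximal rank is $\dim T_\CC$. Hence the critical locus of $\Phi$ is a proper analytic subset of $E$. By Lemma \ref{identity}, it is nowhere dense in $E(\RR)$.

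Next we claim that (iii) holds on a neighbourhood of $x_0$ in $E(\RR)$. If not, then $rp<m$, and there are points $(t_n,w^n)\to x_0$ in $E(\RR)$ and vectors $u_n\in V_\RR\cap H^{1,1}_{t_n}$ outside $\langle w^n\rangle$ with
\[
\dim_{t_n}Z_{\langle w^n,u_n\rangle}\geq N-rp.
\]
We may take $u_n$ to be $Q$-orthogonal to $\langle w^n\rangle$ and of length one for a fixed norm on $V_\RR$. Passing to a subsequence, we may assume $u_n\to u$. The limit is a nonzero vector of $V_\RR\cap H^{1,1}_{t_0}$ orthogonal to $\langle w^0\rangle$. As $Q$ is definite on this space, $W=\langle w^0,u\rangle$ has dimension $r+1$.

Apply semicontinuity to the projection from the total space of $(F^1)^{\oplus(r+1)}$ to $V_\CC^{r+1}$. Its fibre through $(t_n,w^n,u_n)$ is $Z_{\langle w^n,u_n\rangle}$, so we get $\dim_{t_0}Z_W\geq N-rp$. But \eqref{key} gives
\[
\codim_{t_0}Z_W\geq\min((r+1)p,m)>rp.
\]
This contradiction proves the claim.

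Thus (i) and (iii) hold near $x_0$, and (ii) holds on a dense open subset of $E(\RR)$. All three therefore hold on some nonempty open set. They are invariant under scaling $w$, so we can take for $\Omega$ the union of the positive multiples of that set.
\end{proof}

\begin{lemma}\label{identity}
Let $M$ be a connected complex manifold with an anti-holomorphic involution, and let $M(\RR)$ be the fixed locus. A proper closed analytic subset of $M$ meets $M(\RR)$ in a nowhere dense subset. The complement in $M(\RR)$ of countably many such subsets is dense.
\end{lemma}

\begin{proof}
Near a fixed point, the involution is complex conjugation in suitable coordinates. A holomorphic function that vanishes on a neighbourhood of $0$ in $\RR^k$ vanishes near $0$ in $\CC^k$. So an analytic subset containing a nonempty open subset of $M(\RR)$ has an interior point in $M$, and hence equals $M$. The second assertion is Baire's theorem.
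\end{proof}

\section{Hodge Loci Through a Generic Point}\label{generic}

Our aim here is to prove \eqref{key}. Put $\nu=\rk\VV$ and $\mathbf G=\SO(V_\QQ,Q)$. Since $\nu\geq5$, every proper normal subgroup of $\mathbf G$ is central. Let $D$ be the orbit under $\mathbf G(\RR)$ of the Hodge structure at $b$, and let $\varphi\colon\Delta\to D$ be the local period map. We have $F^1=(F^2)^\perp$, so $D$ is an open subset of the variety of isotropic $p$-planes in $V_\CC$. Its compact dual $\check D$ is this variety whenever $\nu>2p$.

Call $t\in\Delta$ \emph{generic} if $d\varphi$ has rank $m$ at $t$ and the Hodge group (the special Mumford--Tate group) of $V_t$ is $\mathbf G$.

\begin{lemma}\label{existgeneric}
The generic points of $\Delta(\RR)$ are dense in $\Delta(\RR)$.
\end{lemma}

\begin{proof}
The Hodge group is always contained in $\mathbf G$. Outside a countable union of proper analytic subsets of $\Delta$, it contains the identity component of the Zariski closure of the monodromy group \cite[Theorem 1]{And}. That component is $\mathbf G$ by Condition \ref{cond}. The rank of $d\varphi$ drops on a proper analytic subset. Now apply Lemma \ref{identity}.
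\end{proof}

Let $S\to B_\CC$ be a connected finite \'etale cover over which the monodromy group $\Gamma$ is a torsion-free subgroup of $\mathbf G(\QQ)$. We lift $\Delta$ to $S$. Let $\psi\colon S\to\Gamma\backslash D$ be the period map, and put
\[
\mathcal G=S\times_{\Gamma\backslash D}D\ \subset\ S\times\check D.
\]
This is a complex submanifold of codimension $\dim D$, and it contains the graph of $\varphi$. A \emph{weak Mumford--Tate subvariety} of $S$ is the inverse image under $\psi$ of the image in $\Gamma\backslash D$ of an orbit $\mathbf N(\RR)\cdot x$. Here $x\in D$, and $\mathbf N$ is a normal $\QQ$-subgroup of the Hodge group of $x$.

\begin{theorem}[Bakker--Tsimerman {\cite[Theorem 1.1]{BT}}]\label{AS}
Let $\Sigma\subset S\times\check D$ be an algebraic subvariety, and let $U$ be an irreducible analytic component of $\Sigma\cap\mathcal G$. Suppose that, in $S\times\check D$,
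\[
\codim U<\codim\Sigma+\codim\mathcal G.
\]
Then the image of $U$ in $S$ lies in a proper weak Mumford--Tate subvariety.
\end{theorem}

\begin{proposition}\label{estimate}
Let $t\in\Delta$ be generic, and let $W\subset V_\RR\cap H^{1,1}_t$ be a real subspace of dimension $s$. Every irreducible component of $Z_W$ through $t$ has codimension at least $\min(sp,m)$ in $\Delta$.
\end{proposition}

\begin{proof}
We may assume $s\geq1$. We have $Z_W=\varphi^{-1}(\check D_W)$, where $\check D_W$ is the variety of isotropic $p$-planes in $W_\CC^\perp$. The form $Q$ is definite on $W$, so $W_\CC^\perp$ is nondegenerate, of dimension $\nu-s\geq2p$. The isotropic $p$-planes in a nondegenerate quadratic space of dimension $k\geq2p$ form a smooth variety of pure dimension $p(k-p)-p(p+1)/2$. Hence $\check D_W$ has pure codimension $sp$ in $\check D$.

Suppose that an irreducible component $Z$ of $Z_W$ through $t$ has $\codim Z<\min(sp,m)$. Let $\Sigma$ be the product of $S$ with the component of $\check D_W$ that contains $\varphi(Z)$. The graph of $\varphi|_Z$ lies in an irreducible component $U$ of $\Sigma\cap\mathcal G$, and
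\[
\codim U\leq\codim_\Delta Z+\dim D<sp+\dim D=\codim\Sigma+\codim\mathcal G.
\]
By Theorem \ref{AS}, $Z$ lies in a proper weak Mumford--Tate subvariety, defined by some orbit $\mathbf N(\RR)\cdot x$.

This orbit contains a $\Gamma$-translate $x'$ of $\varphi(t)$. The Hodge group of $x'$ is $\mathbf G$, because $t$ is generic. On the other hand $x'$ is conjugate to $x$ by a real point of the Hodge group of $x$, so the Hodge group of $x'$ is contained in that of $x$. Thus $x$ has Hodge group $\mathbf G$, and $\mathbf N$ is normal in $\mathbf G$. We cannot have $\mathbf N=\mathbf G$, since the subvariety is proper. So $\mathbf N$ is central, and the orbit is a single point.

It follows that $\varphi(Z)$ lies in the countable set $\Gamma\cdot\varphi(t)$. Hence $\varphi$ is constant on $Z$. But $\varphi$ has constant rank $m$ near $t$, so its fibre has codimension $m$ there. This contradicts $\codim Z<m$.
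\end{proof}

\section{Line Bundles on the Real Locus}\label{reallocus}

This section collects two facts needed for Theorem \ref{appl}.B. Both are standard in substance, and we include proofs. Let $X\subset\PP^3_\RR$ be a smooth surface with $X(\RR)\neq\emptyset$. Then $M=X(\CC)$ is a simply connected closed four-manifold, on which $G=\mathrm{Gal}(\CC/\RR)$ acts preserving the orientation. Put
\[
\Lambda^-=\{\lambda\in H^2(M,\ZZ):\ \sigma^*\lambda=-\lambda\}.
\]
We have $\Pic X=(\Pic X_\CC)^G$, because $X$ has a real point. By the Lefschetz theorem on $(1,1)$-classes, $c_1$ therefore identifies $\Pic X$ with $\Lambda^-\cap H^{1,1}$.

\begin{lemma}\label{beta}
There is a surjective homomorphism $\beta\colon\Lambda^-\to H^1(X(\RR),\ZZ/2)$, depending only on the $G$-manifold $M$, such that $\beta(c_1(L))=w_1(L(\RR))$ for all $L\in\Pic X$.
\end{lemma}

\begin{proof}
We use equivariant cohomology, as in \cite[\S1]{BW1}. Let $\ZZ(1)$ be $\ZZ$ with the sign action. The group $H^q(G,\ZZ(1))$ is $\ZZ/2$ for odd $q$ and zero for even $q$. Let $\omega$ generate $H^1(G,\ZZ(1))$.

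Consider the Hochschild--Serre spectral sequence of $M$. We have $H^1(M,\ZZ)=0$, and $H^3(G,\ZZ(1))$ injects into $H^3_G(M,\ZZ(1))$ because $M$ has a fixed point. Hence
\[
H^2_G(M,\ZZ(1))=H^2(M,\ZZ(1))^G=\Lambda^-.
\]
The group $G$ acts trivially on the surface $X(\RR)$. So the spectral sequence $H^i(X(\RR),H^q(G,\ZZ(1)))$ degenerates, by parity and dimension. It identifies both $H^2_G(X(\RR),\ZZ(1))$ and $H^4_G(X(\RR),\ZZ(1))$ with $H^1(X(\RR),\ZZ/2)$. By the periodicity of the cohomology of $G$, multiplication by $\omega^2$ is an isomorphism between these two groups.

Define $\beta$ to be restriction to $X(\RR)$ in degree two. The equivariant first Chern class of $L$ lifts $c_1(L)$ and restricts to $w_1(L(\RR))$ \cite{Kahn}. It remains to prove that $\beta$ is onto. We use the commutative square
\[
\begin{array}{ccc}
H^2_G(M,\ZZ(1))&\xrightarrow{\ \omega^2\ }&H^4_G(M,\ZZ(1))\\[2pt]
\big\downarrow{\scriptstyle\beta}&&\big\downarrow\\[2pt]
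H^2_G(X(\RR),\ZZ(1))&\xrightarrow{\ \sim\ }&H^4_G(X(\RR),\ZZ(1)).
\end{array}
\]
The right arrow is onto, because $H^5_G(M,X(\RR);\ZZ(1))=0$. Indeed, $G$ acts freely on the four-manifold $M\setminus X(\RR)$.

For the top arrow, the extensions $0\to\ZZ(j+1)\to\ZZ[G]\to\ZZ(j)\to0$ give exact sequences
\[
H^k_G(M,\ZZ(j))\xrightarrow{\ \omega\ }H^{k+1}_G(M,\ZZ(j+1))\longrightarrow H^{k+1}(M,\ZZ(j+1))^G.
\]
The last group vanishes for $(k,j)=(2,1)$, since $H^3(M,\ZZ)=0$. It vanishes for $(k,j)=(3,0)$, since $\sigma$ preserves the orientation of $M$. So the top arrow is onto, and hence so is $\beta$.
\end{proof}

\begin{lemma}[compare {\cite[Theorem 12.4.11]{BCR}}]\label{approx}
Let $\gamma\subset X(\RR)$ be a compact one-dimensional $C^\infty$ submanifold whose Poincar\'e dual lies in $H^1_{\rm alg}(X(\RR),\ZZ/2)$. Then $\gamma$ is a $C^\infty$ limit of real loci of smooth real algebraic curves on $X$.
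\end{lemma}

\begin{proof}
Let $\gamma$ be dual to $w_1(L(\RR))$. Then $\gamma$ is the transverse zero set of a $C^\infty$ section $s$ of $L(\RR)$. Put $q=x_0^2+\dots+x_3^2$. Multiplication by $q^k$ identifies the real loci of $L$ and $L(2k)$, so we may assume that $L$ is very ample.

Write $s=\sum f_js_j$, with $s_j\in H^0(X,L)$ and $f_j\in C^\infty(X(\RR))$. The functions $x_ix_l/q$ embed $\PP^3(\RR)$ in a Euclidean space. By the Weierstrass theorem, we can approximate the $f_j$ in the $C^\infty$ topology by quotients $g_j/q^k$, where the $g_j$ are real forms of a common degree $2k$. Then $s'=\sum g_js_j$ is a section of $L(2k)$, and $s'/q^k$ is close to $s$. By Bertini's theorem, a small real perturbation of $s'$ defines a smooth curve. By transversality, its real locus is close to $\gamma$.
\end{proof}

\section{Proof of Theorem \ref{appl}}\label{proofs}

We check Condition \ref{cond} with the following theorem of Deligne \cite[\S4.4]{Del}. For the smooth members of a very ample linear system on a smooth projective complex threefold, the monodromy group of the vanishing cohomology is either finite or Zariski dense in the orthogonal group. If it is finite, then the period map is constant, by the theorem of the fixed part. So for these families
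\begin{equation}\label{check}
\rk\VV\geq5\ \text{ and }\ m>0\quad\Longrightarrow\quad\text{Condition \ref{cond} holds.}
\end{equation}

\subsection{Picard numbers of real surfaces in $\PP^3$}

\begin{proof}[Proof of Theorem \ref{appl}.A]
Let $H=c_1(\mathcal O_X(1))$, and let $\VV_\ZZ=H^\perp$ be the primitive cohomology of the universal family over $B_d$. It has $p=p_d$ and rank $2p_d+h_d-1\geq21$.

Let $R$ be the Jacobian ring of a smooth surface of degree $d$. The differential of the period map is the composite of the surjection $T_tB_d(\CC)\to R_d$ with the multiplication map $R_d\to\mathrm{Hom}(R_{d-4},R_{2d-4})$. The latter is injective by Macaulay's theorem \cite[Chapter 6]{Voi03}. Thus $m=\dim R_d=m_d$, and Condition \ref{cond} holds by \eqref{check}.

For $X\in K$, the involution $\sigma^*$ is trivial on $H^0$ and $H^4$. It sends $H$ to $-H$, and has trace zero on $H^{2,0}\oplus H^{0,2}$. The Lefschetz fixed point formula gives $\chi=1+a^+-a^-$. Since $a^++a^-=h_d-1$, we find
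\begin{equation}\label{comessatti}
a^-(K)=\frac{h_d-\chi}{2},\qquad a^+(K)=\frac{h_d+\chi-2}{2}.
\end{equation}

Galois conjugation acts on $\Pic X_\CC=H^2(X(\CC),\ZZ)\cap H^{1,1}$ by $-\sigma^*$, and $\Pic X$ has finite index in the invariants. Therefore
\[
\rk\Pic X=1+\rho^-,\qquad\rk\Pic X_\CC=1+\rho^++\rho^-.
\]
The statement for general $(r^+,r^-)$ now follows from Theorem \ref{main} and \eqref{comessatti}.

By the Lefschetz hyperplane theorem, $H$ is not divisible in the lattice $H^2(X(\CC),\ZZ)$. So $\Pic X\neq\ZZ\cdot\mathcal O_X(1)$ is equivalent to $\rho^-\geq1$. As $p_d<m_d$, the first statement is Theorem \ref{main} for $(r^+,r^-)=(0,1)$. Finally, $a^++a^->0$, so on each component at least one of the pairs $(1,0)$ and $(0,1)$ is allowed. This gives the last statement.
\end{proof}

\subsection{Algebraic classes and approximation of curves}

\begin{proof}[Proof of Theorem \ref{appl}.B]
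Let $b$ be the point corresponding to $X$, and take $\Delta$ as in Section \ref{family}. Over $\Delta(\RR)$, the family $X_t(\CC)$ is trivial as a family of $G$-manifolds. We may thus regard $\Lambda^-$, $H^1(X_t(\RR),\ZZ/2)$ and the map $\beta$ of Lemma \ref{beta} as independent of $t$. We have $\beta(H)=\eta$ and
\[
H^1_{\rm alg}(X_t(\RR),\ZZ/2)=\beta(\Lambda^-\cap H^{1,1}_t).
\]
If this group equals $A$, then the free group $\Pic X_t/\ZZ H$ maps onto $A/\langle\eta\rangle$. Its rank is at most $a^-$, so $r\leq a^-$. By \eqref{comessatti}, this says $\chi\leq h_d-2r$.

Conversely, suppose that $r\leq a^-$. By Lemma \ref{beta}, we can choose $\lambda_1,\dots,\lambda_r\in\Lambda^-$ such that the $\beta(\lambda_i)$ lie in $A$ and give a basis of $A/\langle\eta\rangle$. Write $\lambda_i=c_iH+v_i$, with $c_i\in\QQ$ and $v_i\in V^-_\QQ$.

Apply Theorem \ref{precise} with $e=2$ and all signs equal to $-$. We obtain $t\in\Delta(\RR)$ and $u_i\in V_\ZZ^-\subset\Lambda^-$ such that the vectors $v_i+2u_i$ form a basis of $V_\QQ\cap H^{1,1}_t$. Then $\Pic X_t$ is the saturation in $\Lambda^-$ of the subgroup
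\[
P=\langle H,\ \lambda_1+2u_1,\ \dots,\ \lambda_r+2u_r\rangle,
\]
and $\beta(P)=A$.

The listed generators of $P$ are linearly independent in $\Lambda^-/2\Lambda^-$. To see this, apply $\beta$ to a relation and reduce modulo $\eta$. This shows that the relation can involve only $H$, and $H$ is not divisible by $2$. Hence $P$ has odd index in its saturation, and $\beta(\Pic X_t)=\beta(P)=A$. Since $\Delta$ can be taken arbitrarily small, the first assertion is proved.

Now assume $\chi<h_d$, so that $a^-\geq1$. Let $A$ be generated by $\eta$ and the Poincar\'e dual of $\gamma$. Then $r\leq1$, and the first assertion provides surfaces $X_n\to X$ with $H^1_{\rm alg}(X_n(\RR),\ZZ/2)=A$. The trivialization of the family carries $\gamma$ to submanifolds $\gamma_n\subset X_n(\RR)$, which converge to $\gamma$ in the $C^\infty$ topology and whose classes lie in $A$. By Lemma \ref{approx}, each $\gamma_n$ can be approximated as closely as we wish by the real locus of a smooth real algebraic curve $C_n\subset X_n$.
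\end{proof}

\subsection{Surfaces in a real threefold}

\begin{proof}[Proof of Theorem \ref{appl}.C]
The map \eqref{green} factors through the differential of the period map at $t$. Its surjectivity therefore gives $m\geq p>0$. By \eqref{check}, Condition \ref{cond} holds. By Theorem \ref{main} with $(r^+,r^-)=(0,1)$, the set $\{t\in K:\rho^-(t)\geq1\}$ is dense in $K$ if $a^-(K)>0$, and is empty otherwise.

It remains to identify this set. The decomposition
\[
H^2(X_t(\CC),\QQ)=H^2(Y(\CC),\QQ)\oplus V_{\QQ,t}
\]
is compatible with the Hodge structures and with $F_\infty$. If the class of a real line bundle does not lie in the first summand, its second component is a nonzero Hodge class in $V^-_{\QQ,t}$. Conversely, a nonzero Hodge class $\lambda\in V^-_{\ZZ,t}$ is, modulo torsion, the class of a line bundle $L$ on $(X_t)_\CC$. The tensor product of $L$ with its Galois conjugate is defined over $\RR$, and has class $\lambda-F_\infty\lambda=2\lambda$. This class does not come from $Y$.
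\end{proof}

\begin{thebibliography}{CHM88}

\bibitem[And92]{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem[BT19]{BT} B. Bakker and J. Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019), 77--94.

\bibitem[BKU24]{BKU} G. Baldi, B. Klingler and E. Ullmo, \emph{Non-density of the exceptional components of the Noether--Lefschetz locus}, Int. Math. Res. Not. (2024), no. 21, 13642--13650.

\bibitem[Ben18]{Ben18} O. Benoist, \emph{Sums of three squares and Noether--Lefschetz loci}, Compositio Math. 154 (2018), 1048--1065.

\bibitem[Ben19]{Ben19} O. Benoist, \emph{The period-index problem for real surfaces}, Publ. Math. IH\'ES 130 (2019), 63--110.

\bibitem[BW20a]{BW1} O. Benoist and O. Wittenberg, \emph{On the integral Hodge conjecture for real varieties, I}, Invent. Math. 222 (2020), 1--77.

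\bibitem[BW20b]{BW2} O. Benoist and O. Wittenberg, \emph{On the integral Hodge conjecture for real varieties, II}, J. \'Ec. polytech. Math. 7 (2020), 373--429.

\bibitem[BCR98]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CHM88]{CHM} C. Ciliberto, J. Harris and R. Miranda, \emph{General components of the Noether--Lefschetz locus and their density in the space of all surfaces}, Math. Ann. 282 (1988), 667--680.

\bibitem[Del80]{Del} P. Deligne, \emph{La conjecture de Weil. II}, Publ. Math. IH\'ES 52 (1980), 137--252.

\bibitem[ES22]{ES} S. Eterovi\'c and T. Scanlon, \emph{Likely intersections}, arXiv:2211.10592.

\bibitem[Fis76]{Fis} G. Fischer, \emph{Complex analytic geometry}, Lecture Notes in Math. 538, Springer, 1976.

\bibitem[dGF20]{dGF} O. de Gaay Fortman, \emph{Real moduli spaces and density of non-simple real abelian varieties}, arXiv:2008.12976.

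\bibitem[Kah87]{Kahn} B. Kahn, \emph{Construction de classes de Chern \'equivariantes pour un fibr\'e vectoriel R\'eel}, Comm. Algebra 15 (1987), 695--711.

\bibitem[KU23]{KU} N. Khelifa and D. Urbanik, \emph{Existence and density of typical Hodge loci}, arXiv:2303.16179.

\bibitem[KM16]{KM} J. Koll\'ar and F. Mangolte, \emph{Approximating curves on real rational surfaces}, J. Algebraic Geom. 25 (2016), 549--570.

\bibitem[Man97]{Man} F. Mangolte, \emph{Cycles alg\'ebriques sur les surfaces K3 r\'eelles}, Math. Z. 225 (1997), 559--576.

\bibitem[Sil89]{Sil} R. Silhol, \emph{Real algebraic surfaces}, Lecture Notes in Math. 1392, Springer, 1989.

\bibitem[Voi03]{Voi03} C. Voisin, \emph{Hodge theory and complex algebraic geometry II}, Cambridge University Press, 2003.

\bibitem[Voi06]{Voi06} C. Voisin, \emph{On integral Hodge classes on uniruled or Calabi--Yau threefolds}, in: Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45 (2006), 43--73.

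\end{thebibliography}
\end{document}
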